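\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\uP}{\overline{P}}
\newcommand{\lP}{\underline{P}}
\newcommand{\uH}{\overline{H}}
\newcommand{\lH}{\underline{H}}

\begin{document}

\title[Resolutivity in arbitrary domains]{Resolutivity for the evolutionary $p$-Laplace equation in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

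\begin{abstract}
The upper and lower Perron solutions of the evolutionary $p$-Laplace equation are shown to coincide for all continuous boundary values, in every bounded open subset of space-time and for every $1<p<\infty$. The same holds for Trudinger's equation with positive continuous data and for the porous medium equation with positive Lipschitz data.
\end{abstract}

\maketitle

\section{Introduction}

We study the Dirichlet problem for the evolutionary $p$-Laplace equation
\begin{equation}\label{eq:plap}
\frac{\partial u}{\partial t}\,=\,\div(|\nabla u|^{p-2}\nabla u),\qquad 1<p<\infty,
\end{equation}
in an arbitrary bounded open set $\Theta\subset\R^{n+1}$. Perron's method assigns to a bounded function $f$ on $\partial\Theta$ a lower solution $\lH f$ and an upper solution $\uH f$. One calls $f$ \emph{resolutive} if they agree, so that the method singles out one solution.

For Laplace's equation, N.~Wiener \cite{W} proved that all continuous functions are resolutive, no matter how irregular the domain is. His theorem extends to the heat equation \cite{Wa} and to the stationary $p$-Laplace equation \cite[Chapter 9]{HKM}. For \eqref{eq:plap}, Perron's method was developed by T.~Kilpel\"ainen and P.~Lindqvist \cite{KL} in 1996; see also \cite{BBGP}. To our knowledge, the validity of Wiener's theorem in general domains has remained open for every $p\neq2$. It is immediate when all boundary points are regular, and in a cylinder one can use energy methods. For the porous medium equation, resolutivity in cylinders was proved by J.~Kinnunen, P.~Lindqvist and T.~Lukkari \cite{KLL}, and Perron solutions in general domains were studied in \cite{BBGS}.

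Theorem~\ref{thm:main} settles the problem: \emph{for every $1<p<\infty$, every bounded open set $\Theta$ and every $f\in C(\partial\Theta)$, we have $\lH f=\uH f$.} The proof applies also to the doubly nonlinear equation
\begin{equation}\label{eq:dnl}
\frac{\partial}{\partial t}\,b(u)\,=\,\div(|\nabla u|^{p-2}\nabla u)
\end{equation}
in a range of values where $b'>0$. Theorem~\ref{thm:dnl} gives resolutivity of Lipschitz data for \eqref{eq:dnl}, and of all positive continuous data for Trudinger's equation. We do not treat merely continuous data for a general $b$, nor data that reach a value where $b'$ is zero or infinite.

We take the plan of the proof from the uniqueness theorem of R.~Anttila, P.~Lindqvist and M.~Parviainen \cite{ALP} for Trudinger's equation in a cylinder; see also \cite{AP}. They double the time variable, as S.~Kru\v{z}kov \cite{K} and F.~Otto \cite{O} did, to compare solutions whose boundary values are separated by a gap. Then they squeeze an arbitrary solution between two auxiliary ones and close the gap. The statement with a gap that we need is
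\[
f_1<f_2\ \text{ on }\partial\Theta\qquad\Longrightarrow\qquad \uH f_1\,\le\,\lH f_2\ \text{ in }\Theta .
\]
Here the \emph{upper} solution is on the left, and neither solution need attain its boundary values. Our new step is to place a polynomial $\psi$ in the gap and to split the difference of two solutions into the part above $\psi$ and the part below $\psi$. In each part we approximate only one of the two solutions. This makes both parts compactly supported in $\Theta$, while the errors stay below one fixed finite measure on $\Theta$. Since such a measure has little mass near the boundary, no information about $\partial\Theta$ is needed.

\section{Preliminaries}\label{sec:prelim}

Let $I\subset\R$ be an open interval and let $b\in C^2(I)$ satisfy $b'>0$. Equation \eqref{eq:plap} is the case $b(u)=u$, $I=\R$. On $I=(0,\infty)$, the choice $b(u)=u^{p-1}$ gives Trudinger's equation, and $b(u)=u^{1/m}$ with $p=2$ gives the porous medium equation for $b(u)$.

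We write $z=(x,t)$, $u\vee v=\max\{u,v\}$, $u\wedge v=\min\{u,v\}$ and $u^+=u\vee0$. The symbols $\nabla$ and $\div$ refer to $x$, and $\Div$ is the divergence in $(x,t)$. The map $A(\xi)=|\xi|^{p-2}\xi$ satisfies
\begin{equation}\label{eq:mono}
\langle A(\xi)-A(\xi'),\xi-\xi'\rangle\,\ge\,c_p\,(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\qquad c_p>0.
\end{equation}

For an open set $G\subset\R^{n+1}$, let $X(G)$ consist of the continuous functions $u:G\to I$ with $\nabla u\in L^p_{\rm loc}(G)$. For $u,v\in X(G)$ put
\[
F(u)=\bigl(-A(\nabla u),\,b(u)\bigr),\qquad Lu=\Div F(u)=\partial_tb(u)-\div A(\nabla u),
\]
and
\begin{align*}
D(u,v)&=F(u\vee v)-F(v)\\
&=\Bigl(-\chi_{\{u>v\}}\bigl(A(\nabla u)-A(\nabla v)\bigr),\ \bigl(b(u)-b(v)\bigr)^+\Bigr).
\end{align*}
Since $\nabla u=\nabla v$ almost everywhere on $\{u=v\}$, we have
\begin{equation}\label{eq:lattice}
F(u\vee v)+F(u\wedge v)=F(u)+F(v).
\end{equation}
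Let $\psi\in X(G)$. Applying \eqref{eq:lattice} to the pairs $(u\vee v,\psi)$ and $(v,\psi)$ and subtracting, we obtain
\begin{equation}\label{eq:split}
D(u,v)=D(u\vee\psi,\,v\vee\psi)+D(u\wedge\psi,\,v\wedge\psi).
\end{equation}

\begin{definition}\label{def:perron}
A function $u\in X(G)$ is a \emph{solution}, \emph{supersolution} or \emph{subsolution} if $Lu=0$, $Lu\ge0$ or $Lu\le0$, respectively, in the sense of distributions. Let $f:\partial\Theta\to I$ be continuous. An \emph{upper function} is a supersolution $u$ in $\Theta$ with
\[
\liminf_{\Theta\ni z\to z_0}u(z)>f(z_0)\qquad\text{for all }z_0\in\partial\Theta .
\]
A \emph{lower function} is a subsolution $v$ with $\limsup v<f$ at every boundary point. We denote by $\uP f$ the infimum of the upper functions and by $\lP f$ the supremum of the lower functions.
\end{definition}

{\bf Remark.} For equation \eqref{eq:plap}, the usual upper solution $\uH f$ is the infimum of all $p$-superparabolic functions that are bounded below and satisfy $\liminf u\ge f$ on $\partial\Theta$, and $\lH f=-\uH(-f)$. We use two facts from \cite{KL} (see also \cite{BBGP}): continuous supersolutions are $p$-superparabolic, and $\lH f\le\uH f$. They give
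\begin{equation}\label{eq:HP}
\lP f\,\le\,\lH f\,\le\,\uH f\,\le\,\uP f .
\end{equation}
It is therefore enough to prove that $\lP f=\uP f$. Strict inequalities in the definition of Perron solutions were used earlier in \cite{BBGS}.

\medskip

After Corollary~\ref{cor:compact} we shall see that there is no loss in assuming that
\begin{equation}\label{eq:b}
I=\R\quad\text{and}\quad b''\text{ has compact support.}
\end{equation}
Assume this for the rest of the section. In the variable $\rho=b(u)$ we have
\begin{equation}\label{eq:rho}
Lu=\partial_t\rho-\div\bigl(a(\rho)A(\nabla\rho)\bigr),\qquad a=(b'\circ b^{-1})^{1-p},
\end{equation}
where $a$ is Lipschitz continuous and lies between two positive constants. Thus the standard interior estimate applies: a bounded weak solution of $Lu=g$ with $g\in L^\infty$ is locally H\"older continuous, and the estimate depends on $u$ and $g$ only through their bounds. See \cite[Chapters III and IV, Theorem 1.1]{DB}, and \cite{LSU} for $p=2$.

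\begin{lemma}\label{lem:compactness}
Let $u_j\in X(G)$ be uniformly bounded. Suppose that for each open $G'\Subset G$ the sequence $Lu_j$ is bounded in $L^\infty(G')$ from some index on. Then there is $u\in X(G)$ such that, along a subsequence,
\begin{equation}\label{eq:conv}
u_j\to u\ \text{ locally uniformly},\qquad \nabla u_j\to\nabla u\ \text{ in }L^p_{\rm loc}(G).
\end{equation}
\end{lemma}

\begin{proof}
The H\"older estimate gives a locally uniformly convergent subsequence. Let $\rho_j=b(u_j)$ and $0\le\varphi\in C_0^\infty(G)$. The test function $\rho_j\varphi^p$ in \eqref{eq:rho} shows that $\nabla\rho_j$ is bounded in $L^p_{\rm loc}$. Now test the difference of the equations for $\rho_i$ and $\rho_j$ with $(\rho_i-\rho_j)\varphi$. Both $\rho_i-\rho_j$ and $a(\rho_i)-a(\rho_j)$ tend to zero uniformly on the support of $\varphi$. Hence
\[
\int\varphi\,\langle A(\nabla\rho_i)-A(\nabla\rho_j),\nabla\rho_i-\nabla\rho_j\rangle\d z\,\to\,0\qquad\text{as }i,j\to\infty.
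\]
By \eqref{eq:mono}, and H\"older's inequality if $p<2$, the gradients form a Cauchy sequence in $L^p_{\rm loc}$.
\end{proof}

The convergence \eqref{eq:conv} is preserved under taking the maximum or minimum with a fixed function in $X(G)$, and it implies $F(u_j)\to F(u)$ in $L^1_{\rm loc}(G)$.

\begin{lemma}\label{lem:poly}
If $\psi$ is a polynomial, then $L\psi\in L^1_{\rm loc}(\R^{n+1})$.
\end{lemma}

\begin{proof}
Only $p<2$ needs attention. The $x_i$-derivative of the field $(\delta+|\nabla\psi|^2)^{(p-2)/2}\nabla\psi$ is bounded, uniformly in $\delta>0$, by
\[
C\sum_l|\partial_l\psi|^{p-2}\,|\partial_i\partial_l\psi|,
\]
where terms with $\partial_l\psi\equiv0$ are omitted. On a line parallel to the $x_i$-axis, $\partial_l\psi$ has at most $\deg\psi$ intervals of monotonicity, and $|r|^{p-2}$ is locally integrable on $\R$. So the majorant is locally integrable, and we may let $\delta\to0$.
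\end{proof}

\section{Comparison principle}\label{sec:comp}

The inequality $\lP f\le\uP f$ is easy, because a lower function can exceed an upper function only on a compact subset of $\Theta$. This section is devoted to an inequality in the opposite direction.

\begin{theorem}[\textsf{Comparison Principle}]\label{thm:comp}
Let $1<p<\infty$ and let $\Theta\subset\R^{n+1}$ be bounded and open. Suppose that $f_1,f_2:\partial\Theta\to I$ are continuous and $f_1<f_2$. Then there is a solution $u$ of \eqref{eq:dnl} such that
\[
\uP f_1\,\le\,u\,\le\,\lP f_2\qquad\text{in }\Theta .
\]
\end{theorem}

We begin with a local inequality of Kato's type. Its proof is the doubling argument of \cite{O,C,ALP}, carried out with measures on the right-hand side. Assumption \eqref{eq:b} is not used in it.

\begin{lemma}\label{lem:kato}
Let $u,v\in X(G)$, let $\mu,\nu$ be non-negative Radon measures on $G$, and let $\kappa\in\R$. Suppose that
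\begin{equation}\label{eq:katohyp}
Lu\le\kappa+\mu\qquad\text{and}\qquad Lv\ge\kappa-\nu
\end{equation}
in an open set containing $\{u\ge v\}$. Then $\Div D(u,v)\le\mu+\nu$ in $G$.
\end{lemma}

\begin{proof}
The field $D(u,v)$ vanishes in the open set $\{u<v\}$. By a partition of unity, it suffices to consider a test function $\varphi\ge0$ supported in a box in a neighbourhood of which \eqref{eq:katohyp} holds. Take $0\le\phi\in C_0^\infty(-1,1)$ with integral one. For small $\lambda,\sigma>0$ set
\[
\gamma(x,t,s)=\frac1\lambda\,\phi\Bigl(\frac{t-s}\lambda\Bigr)\varphi\Bigl(x,\frac{t+s}2\Bigr),\qquad \eta(r)=\frac{r^+}{\sigma}\wedge1 .
\]
Below, $u$ is evaluated at $(x,t)$ and $v$ at $(x,s)$, and $\zeta=\eta(u-v)\gamma$. Define
\[
q_1(y,w)=\int_w^y\eta(r-w)\,b'(r)\d r,\qquad q_2(y,w)=\int_w^y\eta(y-r)\,b'(r)\d r .
\]
Because $\eta$ is non-decreasing,
\begin{align}
q_1(y,w)-q_1(y',w)&\le\eta(y-w)\bigl(b(y)-b(y')\bigr),\label{eq:q1}\\
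q_2(y,w)-q_2(y,w')&\le-\eta(y-w)\bigl(b(w)-b(w')\bigr).\label{eq:q2}
\end{align}

For almost every fixed $s$, the average $\zeta_\tau=\frac1\tau\int_t^{t+\tau}\zeta(x,t',s)\d t'$ may be used in the inequality for $u$ when $\tau>0$ is small. Indeed, it is non-negative, continuous and compactly supported, $\partial_t\zeta_\tau$ is bounded, and $\nabla\zeta_\tau\in L^p$. By \eqref{eq:q1},
\begin{align*}
-\iint b(u)\,\partial_t\zeta_\tau\d x\d t&=\iint\frac{b(u(t))-b(u(t-\tau))}\tau\,\zeta\d x\d t\\
&\ge-\iint q_1(u,v)\,\frac{\gamma(x,t+\tau,s)-\gamma(x,t,s)}\tau\d x\d t .
\end{align*}
Letting $\tau\to0$ and using $\zeta\le\gamma$, we get
\[
\iint\bigl(-q_1(u,v)\,\partial_t\gamma+\langle A(\nabla u),\nabla\zeta\rangle-\kappa\zeta\bigr)\d x\d t\,\le\int\gamma\d\mu(x,t).
\]
In the same way, \eqref{eq:q2} gives for almost every fixed $t$
\[
\iint\bigl(-q_2(u,v)\,\partial_s\gamma-\langle A(\nabla v),\nabla\zeta\rangle+\kappa\zeta\bigr)\d x\d s\,\le\int\gamma\d\nu(x,s).
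\]

Integrate each inequality in the remaining time variable and add them. The terms with $\kappa$ cancel. The term containing $\eta'$ is non-negative by \eqref{eq:mono}, and we drop it. As $\sigma\to0$, both $q_1(u,v)$ and $q_2(u,v)$ converge boundedly to $(b(u)-b(v))^+$. Therefore
\begin{align*}
&-\iiint\bigl(b(u)-b(v)\bigr)^+(\partial_t+\partial_s)\gamma\d x\d t\d s\\
&\qquad+\iiint\chi_{\{u>v\}}\langle A(\nabla u)-A(\nabla v),\nabla\gamma\rangle\d x\d t\d s\\
&\qquad\qquad\le\iint\gamma\d s\d\mu(x,t)+\iint\gamma\d t\d\nu(x,s).
\end{align*}
The operator $\partial_t+\partial_s$ acts only on the factor $\varphi$. Now let $\lambda\to0$. Translations are continuous in $L^1$, and the characteristic function converges off the set $\{u(x,t)=v(x,t)\}$. On that set $A(\nabla u)=A(\nabla v)$ almost everywhere. The limit is thus $\langle\Div D(u,v),\varphi\rangle\le\int\varphi\d(\mu+\nu)$.
\end{proof}

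\begin{corollary}\label{cor:compact}
In Lemma~\ref{lem:kato}, suppose that $\mu=\nu=0$ and $\{u>v\}\Subset G$. Then $u\le v$. In particular, $\lP f\le\uP f$.
\end{corollary}

\begin{proof}
Since $D(u,v)$ has compact support, we may test $\Div D(u,v)\le0$ with $T-t$ for a large $T$. This gives $\int(b(u)-b(v))^+\d z\le0$.
\end{proof}

We can now justify \eqref{eq:b}. Let $J\subset I$ be a compact interval that contains the range of $f$ in its interior. An upper function is at least $\min f$, by the corollary. Its minimum with $\max J$ is again an upper function, by Lemma~\ref{lem:kato} and \eqref{eq:lattice}. Hence $\uP f$ is determined by the upper functions with values in $J$, and likewise for $\lP f$. We may therefore redefine $b$ outside $J$, and we assume \eqref{eq:b} for the rest of this section.

Next we introduce the solutions that will be compared.

\begin{definition}\label{def:aux}
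Let $\psi$ be a Lipschitz function on $\R^{n+1}$. A solution $u$ in $\Theta$ is an \emph{auxiliary solution for $\psi$} if it is the limit, in the sense of \eqref{eq:conv}, of functions $u_j\in X(\Theta)$ with the following properties.
\begin{enumerate}
\item $Lu_j\le0$ in $\{u_j>\psi\}$, and $Lu_j\ge0$ in $\{u_j<\psi\}$.
\item $|u_j-\psi|\le\eps_j$ outside a compact set $K_j\subset\Theta$, where $\eps_j\to0$.
\end{enumerate}
\end{definition}

We construct such solutions by penalization. After a translation in time, $\Theta\Subset Q=B\times(0,T)$ for some ball $B$. Let $\Psi=b(\psi)$ and let $\alpha,\beta\in L^\infty(Q)$ be non-negative. Consider the problem
\begin{equation}\label{eq:pen}
\begin{cases}
\partial_t\rho-\div\bigl(a(\rho)A(\nabla\rho)\bigr)=-\alpha(\rho-\Psi)^++\beta(\Psi-\rho)^+\quad\text{in }Q,\\
\rho-\Psi\in L^p(0,T;W_0^{1,p}(B))\cap C([0,T];L^2(B)),\\
\rho(\cdot,0)=\Psi(\cdot,0).
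\end{cases}
\end{equation}
It has a solution with $\inf_Q\Psi\le\rho\le\sup_Q\Psi$. To see this, truncate a given $\bar\rho\in L^1(Q)$ to this interval and insert the result in place of $\rho$ in $a$ and on the right-hand side. The resulting monotone problem has a unique solution $\rho$, see \cite[Chapter 2, Section 1]{L}. The map $\bar\rho\mapsto\rho$ is continuous in $L^1(Q)$, and its range is relatively compact by the energy estimate and the Aubin--Lions lemma. Schauder's theorem provides a fixed point. The test functions $(\rho-\sup_Q\Psi)^+$ and $(\inf_Q\Psi-\rho)^+$ show that the truncation does not affect it.

We fix one such solution and write $h[\alpha,\beta]=b^{-1}(\rho)$. By the H\"older estimate, this function belongs to $X(Q)$. It has property (1) of Definition~\ref{def:aux}. Testing \eqref{eq:pen} with $\rho-\Psi$ and discarding the penalty terms, we also find
\begin{equation}\label{eq:energy}
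\int_Q|\nabla\rho|^p\d z\,\le\,C,
\end{equation}
where $C$ depends only on $p$, $b$, $Q$ and the Lipschitz constant of $\Psi$. Let
\[
N_r=\{z\in Q:\ \dist(z,\R^{n+1}\setminus\Theta)<r\}.
\]
The sets $\Theta\setminus N_r$ are compact and exhaust $\Theta$ as $r\to0$.

\begin{lemma}\label{lem:barrier}
For each $j\ge1$ there is a number $k_j$, independent of $\alpha$ and $\beta$, such that $h=h[\alpha,\beta]$ satisfies
\begin{align*}
h&\le\psi+1/j\ \text{ in }\Theta\cap N_{1/j},\qquad\text{if }\alpha\ge k_j\text{ in }N_{2/j},\\
h&\ge\psi-1/j\ \text{ in }\Theta\cap N_{1/j},\qquad\text{if }\beta\ge k_j\text{ in }N_{2/j}.
\end{align*}
\end{lemma}

\begin{proof}
Put $\eps=1/j$. Choose $0<\delta<\eps\wedge\dist(\Theta,\partial Q)$ so that $\psi$ oscillates by at most $\eps/2$ on balls of radius $\delta$. Let $z_0=(x_0,t_0)\in\Theta\cap N_\eps$. In the ball $G=\{|z-z_0|<\delta\}\subset N_{2\eps}$ consider
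\[
\omega(x,t)=\psi(z_0)+\eps+M\bigl(|x-x_0|^{p/(p-1)}+|t-t_0|^2\bigr).
\]
Fix $M$, independently of $z_0$, so that $\omega>\sup_Q\psi\ge h$ on $\partial G$. Since $\div A(\nabla\omega)$ is constant, $L\omega\ge-M'$ in $G$ with $M'$ independent of $z_0$.

The compact set $G\cap\{h\ge\omega\}$ lies in the open set $G\cap\{h>\psi+\eps/4\}$. There $Lh\le-\frac14k_j\eps\inf b'\le-M'$, provided that $k_j$ is large. Corollary~\ref{cor:compact} with $\kappa=-M'$ yields $h(z_0)\le\omega(z_0)=\psi(z_0)+\eps$. The lower bound is symmetric.
\end{proof}

By removing the two penalties from $\Theta$ one after the other, we reach the Perron solutions.

\begin{proposition}\label{prop:exist}
For every Lipschitz function $\psi$ there are auxiliary solutions $u^*$ and $u_*$ such that, for all $f\in C(\partial\Theta)$,
\[
\uP f\le u^*\ \text{ if }f<\psi\text{ on }\partial\Theta,\qquad u_*\le\lP f\ \text{ if }f>\psi\text{ on }\partial\Theta .
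\]
\end{proposition}

\begin{proof}
Let $\alpha_j=k_j\chi_{N_{2/j}}$ and $h_{ij}=h[\alpha_i,\alpha_j]$. First keep $j$ fixed. On a given compact subset of $\Theta$ we have $\alpha_i=0$ for large $i$, and then $Lh_{ij}$ is non-negative and bounded independently of $i$. By Lemma~\ref{lem:compactness}, a subsequence of $h_{ij}$ converges as $i\to\infty$ to a supersolution $w_j$ in $\Theta$. By Lemma~\ref{lem:barrier}, $w_j\ge\psi-1/j$ in $\Theta\cap N_{1/j}$. If $f<\psi$ on $\partial\Theta$, then $w_j$ is an upper function for large $j$, and so $\uP f\le w_j$.

Choose $i=i(j)\ge j$ so that $u_j=h_{ij}$ satisfies $|u_j-w_j|\le1/j$ on $\Theta\setminus N_{1/j}$. By Lemma~\ref{lem:barrier}, $|u_j-\psi|\le1/j$ in $\Theta\cap N_{1/i}$. Moreover $Lu_j=0$ outside $N_{2/j}$. Hence a subsequence of $u_j$ converges to an auxiliary solution $u^*$. The corresponding $w_j$ have the same limit, and thus $\uP f\le u^*$. Interchanging the two penalties gives $u_*$.
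\end{proof}

The following proposition is the main step.

\begin{proposition}[\textsf{Comparison across a gap}]\label{prop:key}
Let $u$ and $v$ be auxiliary solutions for $\psi_1$ and $\psi_2$, respectively. If $\psi_1<\psi_2$ on $\overline\Theta$, then $u\le v$ in $\Theta$.
\end{proposition}

\begin{proof}
Choose a polynomial $\psi$ with $\psi_1<\psi<\psi_2$ on $\overline\Theta$. By Lemma~\ref{lem:poly}, $g=|L\psi|$ belongs to $L^1(\Theta)$. Let $u_j\to u$ and $v_j\to v$ be as in Definition~\ref{def:aux}. Thanks to the gap, for all large $j$
\begin{equation}\label{eq:supports}
\{u_j\ge\psi\}\ \text{ and }\ \{v_j\le\psi\}\ \text{ are compact subsets of }\Theta .
\end{equation}

\emph{Step 1: the truncations produce finite measures.} We have $Lu_j\le0$ in the open set $\{u_j>\psi_1\}$, which contains $\{u_j\ge\psi\}$. By Lemma~\ref{lem:kato}, $g-\Div D(u_j,\psi)$ is a non-negative measure on $\Theta$. Its total mass is $\|g\|_{L^1(\Theta)}$, because $D(u_j,\psi)$ has compact support. Consequently
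\begin{equation}\label{eq:uj}
L(u_j\vee\psi)=L\psi+\Div D(u_j,\psi)\,\le\,2g,
\end{equation}
and this is a measure of total variation at most $3\|g\|_{L^1(\Theta)}$. Likewise $Lv_j\ge0$ in a neighbourhood of $\{\psi\ge v_j\}$, and \eqref{eq:lattice} gives
\begin{equation}\label{eq:vj}
L(v_j\wedge\psi)=L\psi-\Div D(\psi,v_j)\,\ge\,-2g,
\end{equation}
with the same bound for the total variation.

Passing to the limit in the sense of distributions, we see that $L(u\vee\psi)$ and $L(v\wedge\psi)$ are finite signed measures on $\Theta$. Since $Lu=Lv=0$, it follows from \eqref{eq:lattice} that
\[
L(u\wedge\psi)=L\psi-L(u\vee\psi)\qquad\text{and}\qquad L(v\vee\psi)=L\psi-L(v\wedge\psi)
\]
are finite as well. Thus
\[
\mu=4g\d z+|L(u\wedge\psi)|+|L(v\vee\psi)|
\]
is a finite non-negative measure on $\Theta$.

\emph{Step 2: an approximation with compact support.} In the splitting \eqref{eq:split}, replace $u$ by $u_j$ in the first term and $v$ by $v_j$ in the second:
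\[
D_j=D(u_j\vee\psi,\,v\vee\psi)+D(u\wedge\psi,\,v_j\wedge\psi).
\]
Then $D_j\to D(u,v)$ in $L^1_{\rm loc}(\Theta)$. The first term vanishes where $u_j\le\psi$, and the second vanishes where $v_j\ge\psi$. By \eqref{eq:supports}, $D_j$ has compact support in $\Theta$. Applying Lemma~\ref{lem:kato} to each term, and using \eqref{eq:uj} and \eqref{eq:vj}, we obtain
\begin{equation}\label{eq:Dj}
\Div D_j\,\le\,\mu\qquad\text{in }\Theta .
\end{equation}
Note that $\mu$ does not depend on $j$.

\emph{Step 3: conclusion.} Let $e_j\ge0$ be the last component of $D_j$, and let $\theta=T-t$. Take $\varphi\in C_0^\infty(\Theta)$ with $0\le\varphi\le1$. As $D_j$ has compact support, \eqref{eq:Dj} gives
\[
\int_\Theta e_j\d z=\langle\Div D_j,\theta\rangle\,\le\,\langle\Div D_j,\theta\varphi\rangle+T\int_\Theta(1-\varphi)\d\mu .
\]
The first term on the right tends to $\langle\Div D(u,v),\theta\varphi\rangle$. This is non-positive by Lemma~\ref{lem:kato}, because $u$ and $v$ are solutions. By Fatou's lemma,
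\[
\int_\Theta\bigl(b(u)-b(v)\bigr)^+\d z\,\le\,T\int_\Theta(1-\varphi)\d\mu .
\]
Let $\varphi$ increase to $1$ in $\Theta$. Since $\mu(\Theta)<\infty$, the right-hand side tends to zero. Hence $u\le v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Let $u$ be \emph{any} auxiliary solution for a Lipschitz function $\psi$, and let $f\in C(\partial\Theta)$. We claim that
\begin{equation}\label{eq:any}
\uP f\le u\ \text{ if }f<\psi\text{ on }\partial\Theta,\qquad u\le\lP f\ \text{ if }f>\psi\text{ on }\partial\Theta .
\end{equation}
In the first case, $f<\psi-\eps$ on $\partial\Theta$ for some $\eps>0$. Proposition~\ref{prop:exist} provides an auxiliary solution $u^*$ for $\psi-\eps$ with $\uP f\le u^*$, and $u^*\le u$ by Proposition~\ref{prop:key}. The second case is symmetric. It remains to choose a Lipschitz function $\psi$ with $f_1<\psi<f_2$ on $\partial\Theta$ and an auxiliary solution for it.
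\end{proof}

\section{Proof of the resolutivity}

We now close the gap. For the evolutionary $p$-Laplace equation this is done by adding constants.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and let $\Theta\subset\R^{n+1}$ be a bounded open set. Then every $f\in C(\partial\Theta)$ is resolutive for equation \eqref{eq:plap}. More precisely,
\[
\lP f=\lH f=\uH f=\uP f,
\]
and this function is a solution in $\Theta$.
\end{theorem}

\begin{proof}
Let $\eps>0$. When $b(u)=u$, we have $\uP(f-\eps)=\uP f-\eps$. Theorem~\ref{thm:comp}, applied to $f-\eps$ and $f$, gives a solution $u_{-\eps}$ with
\[
\uP f-\eps\,\le\,u_{-\eps}\,\le\,\lP f\,\le\,\uP f .
\]
Hence $\lP f=\uP f$. This function is a uniform limit of solutions, so it is a solution by Lemma~\ref{lem:compactness}. The remaining equalities follow from \eqref{eq:HP}.
\end{proof}

Constants cannot be added to solutions of \eqref{eq:dnl}. As in \cite{ALP}, some regularity of the data makes up for this.

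\begin{theorem}\label{thm:dnl}
Let $1<p<\infty$ and let $\Theta\subset\R^{n+1}$ be a bounded open set. Suppose that either
\begin{enumerate}
\item $b\in C^2(I)$, $b'>0$, and $f:\partial\Theta\to I$ is Lipschitz continuous; or
\item $b(u)=u^{p-1}$ and $f:\partial\Theta\to(0,\infty)$ is continuous.
\end{enumerate}
Then $\lP f=\uP f$, and this function is a solution of \eqref{eq:dnl} in $\Theta$.
\end{theorem}

\begin{proof}
In case (2) the equation is homogeneous. For $0<\lambda<1$, Theorem~\ref{thm:comp} gives a solution between $\uP(\lambda f)=\lambda\uP f$ and $\lP f$. We let $\lambda\to1$.

In case (1) we may assume \eqref{eq:b} and extend $f$ to a Lipschitz function on $\R^{n+1}$. For $0<\eps<1$ define $\psi_\pm$ by $b(\psi_\pm)=b(f)\pm\eps$. Let $\rho_\pm$ solve \eqref{eq:pen} with $\Psi=b(\psi_\pm)$ and with the common coefficients $\alpha=\beta=k_j\chi_{N_{2/j}}$. Here $k_j$ is so large that Lemma~\ref{lem:barrier} applies to both problems. The function $w=\rho_+-\rho_--2\eps$ vanishes on the parabolic boundary of $Q$, and
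\[
\partial_tw-\div Y=-\alpha w,\qquad Y=a(\rho_+)A(\nabla\rho_+)-a(\rho_-)A(\nabla\rho_-).
\]
Put $S=|\nabla\rho_+|+|\nabla\rho_-|$. On the set $\{0<w<\eps\}$ we have $|a(\rho_+)-a(\rho_-)|\le C\eps$. There \eqref{eq:mono} and Young's inequality give
\[
\langle Y,\nabla w\rangle\,\ge\,c\,S^{p-2}|\nabla w|^2-C\eps\,S^{p-1}|\nabla w|\,\ge\,-C\eps^2S^p .
\]
Testing the equation for $w$ with $(w^+/\eps)\wedge1$ and using \eqref{eq:energy}, we obtain for every $t$
\[
\int_B\bigl(w(x,t)-\eps\bigr)^+\d x\,\le\,C\eps\int_QS^p\d z\,\le\,C\eps .
\]
The constants are independent of $j$ and $\eps$.

Along a subsequence $j\to\infty$, the functions $b^{-1}(\rho_\pm)$ converge in $\Theta$ to auxiliary solutions $u_{\pm\eps}$ for $\psi_\pm$. By \eqref{eq:any} and the last estimate,
\[
u_{-\eps}\le\lP f\le\uP f\le u_{+\eps},\qquad\int_\Theta\bigl(b(u_{+\eps})-b(u_{-\eps})\bigr)\d z\le C\eps .
\]
By Lemma~\ref{lem:compactness}, $u_{+\eps}$ and $u_{-\eps}$ converge locally uniformly to solutions along a sequence $\eps\to0$. The integral estimate shows that the two limits agree, which proves the theorem.
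\end{proof}

Finally, the solution of \eqref{eq:plap} can be found by solving the problem in smaller sets, and the result depends neither on these sets nor on how the boundary values are extended. Write $H_\Theta f$ for the function in Theorem~\ref{thm:main}.

\begin{corollary}
Let $f\in C(\overline\Theta)$, and let $\Theta_j\Subset\Theta$ be an increasing sequence of open sets with union $\Theta$. Then $H_{\Theta_j}f\to H_\Theta f$ locally uniformly in $\Theta$.
\end{corollary}

\begin{proof}
An upper function $u$ in $\Theta$ exceeds $f$ outside a compact subset of $\Theta$. For large $j$ it is therefore an upper function in $\Theta_j$, and $H_{\Theta_j}f\le u$. Thus $\limsup_jH_{\Theta_j}f\le\uP f$. Similarly $\liminf_jH_{\Theta_j}f\ge\lP f$. Theorem~\ref{thm:main} gives pointwise convergence, and the interior H\"older estimate makes it locally uniform.
\end{proof}

\begin{thebibliography}{BBGP}

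\bibitem[ALP]{ALP} R.~Anttila, P.~Lindqvist and M.~Parviainen, \emph{Uniqueness of sign-changing solutions to Trudinger's equation}, arXiv preprint, February 2026.

\bibitem[AP]{AP} R.~Anttila and M.~Parviainen, \emph{Uniqueness and comparison principle for Trudinger's parabolic equation with H\"older continuous boundary values}, arXiv:2610.37835.

\bibitem[BBGP]{BBGP} A.~Bj\"orn, J.~Bj\"orn, U.~Gianazza and M.~Parviainen, \emph{Boundary regularity for degenerate and singular parabolic equations}, Calc. Var. Partial Differential Equations \textbf{52} (2015), 797--827.

\bibitem[BBGS]{BBGS} A.~Bj\"orn, J.~Bj\"orn, U.~Gianazza and J.~Siljander, \emph{Boundary regularity for the porous medium equation}, Arch. Ration. Mech. Anal. \textbf{230} (2018), 493--538.

\bibitem[C]{C} J.~Carrillo, \emph{Entropy solutions for nonlinear degenerate problems}, Arch. Ration. Mech. Anal. \textbf{147} (1999), 269--361.

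\bibitem[DB]{DB} E.~DiBenedetto, \emph{Degenerate Parabolic Equations}, Springer, New York, 1993.

\bibitem[HKM]{HKM} J.~Heinonen, T.~Kilpel\"ainen and O.~Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

\bibitem[KL]{KL} T.~Kilpel\"ainen and P.~Lindqvist, \emph{On the Dirichlet boundary value problem for a degenerate parabolic equation}, SIAM J. Math. Anal. \textbf{27} (1996), 661--683.

\bibitem[KLL]{KLL} J.~Kinnunen, P.~Lindqvist and T.~Lukkari, \emph{Perron's method for the porous medium equation}, J. Eur. Math. Soc. \textbf{18} (2016), 2953--2969.

\bibitem[K]{K} S.~N.~Kru\v{z}kov, \emph{First order quasilinear equations in several independent variables}, Math. USSR Sb. \textbf{10} (1970), 217--243.

\bibitem[LSU]{LSU} O.~A.~Lady\v{z}enskaja, V.~A.~Solonnikov and N.~N.~Ural'ceva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., Providence, 1968.

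\bibitem[L]{L} J.-L.~Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, Paris, 1969.

\bibitem[O]{O} F.~Otto, \emph{$L^1$-contraction and uniqueness for quasilinear elliptic-parabolic equations}, J. Differential Equations \textbf{131} (1996), 20--38.

\bibitem[Wa]{Wa} N.~A.~Watson, \emph{Introduction to Heat Potential Theory}, Amer. Math. Soc., Providence, 2012.

\bibitem[Wi]{W} N.~Wiener, \emph{Note on a paper of O.~Perron}, J. Math. Phys. \textbf{4} (1925), 21--32.

\end{thebibliography}

\end{document}
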